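\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\Gm}{\Gamma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\prodl}{\sideset{}{^\la}\prod}

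\title[Modular transformations]{Modular transformations of affine Jacobi polynomials, Macdonald polynomials, and elliptic Dunkl operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the Weyl group invariant theta functions which solve the KZB heat equation of a reduced root system with arbitrary complex multiplicities. The affine Jacobi polynomials form a basis of this space. We express the matrices of the modular group in this basis through Macdonald polynomials and gamma functions. For positive multiplicities the action is unitary, as conjectured by Etingof and Kirillov.
\end{abstract}
\maketitle

\section{Introduction}

Conformal blocks of the WZW model on an elliptic curve with one marked point are theta functions satisfying the Knizhnik--Zamolodchikov--Bernard (KZB) heat equation. For $sl_N$ and the representation $S^{(k-1)N}\C^N$ at the marked point, this is a scalar equation, the heat equation of the elliptic Calogero--Moser Hamiltonian with coupling $k$. The scalar equation makes sense for every root system and for complex multiplicities $k_\al$, although in general no representation stands behind it. Etingof and Kirillov \cite{EK} introduced a distinguished basis of its theta function solutions, the affine Jacobi (or Jack) polynomials. They showed that the modular group acts projectively on their span, and conjectured that the action is unitary.

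For $sl_2$ and integer $k$ the action was computed by Felder, Stevens and Varchenko \cite{FSV}. They use a basis of elliptic hypergeometric integrals and find that the matrix of $S\colon\tau\mapsto-1/\tau$ consists of values of $A_1$-Macdonald polynomials. Hara \cite{Ha} treats the affine Jack polynomials of $sl_2$ by similar integrals. For $sl_N$ and integer $k$, Kirillov \cite{K1,K2} used the equivalence between affine Lie algebras and quantum groups to show that $S$ is given by Macdonald polynomials after some rescaling of the basis. He also constructed an invariant hermitian form, computed it for $sl_2$, and left a formula for $sl_N$ as a conjecture. On the algebraic side, Cherednik \cite{C1,C2} built projective representations of the modular group out of Macdonald polynomials for all root systems.

We compute the action for every reduced irreducible root system, every positive level, and complex multiplicities (Theorem \ref{main}). The answer is an exact formula in the basis of affine Jacobi polynomials. The matrix of $S$ is the matrix of values of Macdonald polynomials, conjugated by an explicit diagonal matrix of gamma functions. Here $q$ need not be a root of unity. For positive multiplicities we obtain a positive definite invariant hermitian form and a product formula for it (Corollary \ref{unitary}). This proves the unitarity conjecture of \cite{EK}. Twisted and nonreduced affine root systems are not considered.

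Neither integral representations nor tensor categories are available in this generality. Instead we extend a conformal block to a function of an auxiliary variable $z$ by means of the elliptic Dunkl operators of \cite{BFV}. The modular transformation interchanges the monodromies along the two periods of $z$. One of them is diagonal on affine Jacobi polynomials, and the other turns out to be given by the Macdonald operators.

The connection that we use is a theta function version of the universal KZB connection of Calaque, Enriquez and Etingof \cite{CEE} and of Toledano Laredo and Yang \cite{TY}. The relation of such connections to double affine Hecke algebras is known from those papers and from \cite{C3,EM}. Passing from the connection to a scalar equation is an idea of Matsuo \cite{Mat} and Cherednik. The reduction of monodromy to rank one follows Heckman and Opdam, see \cite{HS}.

\section{Conformal Blocks and Affine Jacobi Polynomials}

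Let $R$ be a reduced irreducible root system in a Euclidean space $V$ of dimension $r$, with Weyl group $W$, simple roots $\al_1,\dots,\al_r$ and highest root $\theta$. We write $v^2=(v,v)$ and normalize $\theta^2=2$. Let $Q,Q^\vee,P,P^\vee$ be the root, coroot, weight and coweight lattices. We denote by $\le$ the dominance order, by $P_+$ the set of dominant weights, and by $\la^*$ the dominant weight in $-W\la$. Sums and products over $\al$ run over positive roots unless stated otherwise.

Fix an integer $K\ge1$ and a $W$-invariant function $k\colon R\to\C$. Denote
\begin{gather*}
P_K=\{\la\in P_+\mid(\la,\theta)\le K\},\qquad
\rho_k=\tfrac12\sum k_\al\al,\qquad h_k=(\rho_k,\theta)+k_\theta,\\
\ka=K+h_k,\qquad \ka_\al=2\ka/\al^2,\qquad c_\al=k_\al/\ka_\al,\qquad q^s=e^{2\pi is/\ka}.
\end{gather*}
We assume $\ka\ne0$. One has $\sum k_\al(\al,x)^2=h_kx^2$. If $k>0$ and $\al>0$, then
\begin{equation}\label{ineq}
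k_\al\le(\rho_k,\al^\vee),\qquad (\rho_k,\al)+\tfrac12\al^2k_\al\le h_k,
\end{equation}
with equality only for simple $\al$ and for $\al=\theta$, respectively. Indeed, $\al^\vee$ involves a simple coroot of its own length, and for short $\al$ the difference $\theta-\al$ involves a short simple root.

For $\tau$ in the upper half plane put $p=e^{2\pi i\tau}$ and
\[
E(t,\tau)=\frac{\sin\pi t}{\pi}\prod_{n\ge1}\frac{(1-p^ne^{2\pi it})(1-p^ne^{-2\pi it})}{(1-p^n)^2},\qquad
\zeta=\frac{E'}{E},\qquad U=-\zeta'.
\]
Then $U$ is elliptic, and
\begin{equation}\label{modE}
E\Bigl(\frac t\tau,-\frac1\tau\Bigr)=\tau^{-1}e^{\pi it^2/\tau}E(t,\tau),\qquad
U\Bigl(\frac t\tau,-\frac1\tau\Bigr)=\tau^2U(t,\tau)-2\pi i\tau .
\end{equation}
For $x,z\in V_\C$ and $\nu\in P$ write $x_\al=(\al,x)$, $z_\al=(\al^\vee,z)$, $e^\nu=e^{2\pi i(\nu,x)}$, and
\[
\cE=\prod E(x_\al,\tau)^{k_\al},\qquad \cE^\vee=\prod E(z_\al,\tau)^{c_\al}.
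\]
The KZB heat equation is
\begin{equation}\label{KZB}
4\pi i\ka\,\partial_\tau u=\Delta u-\sum\al^2k_\al(k_\al-1)U(x_\al,\tau)\,u,
\end{equation}
where $\Delta$ is the Laplacian in $x$. For $\beta\in P^\vee$ introduce the operators
\[
A_\beta f(x)=f(x+\beta),\qquad
B_\beta f(x)=e^{2\pi i(\beta,Kx-z)+\pi iK\beta^2\tau}f(x+\tau\beta).
\]
Let $\Theta(z,\tau)$ be the space of entire functions fixed by $A_\beta,B_\beta$ for all $\beta\in Q^\vee$. It has dimension $|P/KQ^\vee|$ and is preserved by $A_\beta,B_\beta$ for all $\beta\in P^\vee$. A \emph{conformal block} is a holomorphic function $f(x,\tau)$ such that $f(\cdot,\tau)\in\Theta(0,\tau)^W$ and $u=\cE f$ satisfies \eqref{KZB}.

The next proposition is due to \cite{EK} for integer $k$. We include a proof since we need the dependence on $k$.

\begin{proposition}\label{jacobi}
Let $k$ lie outside a certain locally finite family of hyperplanes in $\{\ka\neq0\}$, which does not meet $\{\operatorname{Re}k\ge0\}$. For each $\la\in P_K$ there is a unique conformal block
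\begin{equation}\label{J}
J_\la=p^{(\la+\rho_k)^2/2\ka}\sum_{n\ge0}\ \sum_{\nu\le\la+n\theta}a_{n,\nu}\,p^ne^\nu,\qquad a_{0,\la}=1.
\end{equation}
These blocks form a basis. They are meromorphic in $k$, with poles only on those hyperplanes.
\end{proposition}
\begin{proof}
Let $L=\cE^{-1}\bigl(4\pi i\ka\partial_\tau-\Delta+\sum\al^2k_\al(k_\al-1)U(x_\al)\bigr)\cE$. It commutes with $W$ and with $A_\beta,B_\beta$ at $z=0$. If $f$ is a section of $\Theta(0,\tau)^W$, then $Lf$ has at most a simple pole on $x_\al=0$, hence no pole, being $W$-invariant. The operators $A_\beta,B_\beta$, $\beta\in P^\vee$, carry this conclusion to all hyperplanes $x_\al\in\Z+\tau\Z$. So $L$ acts on sections of $\Theta(0,\tau)^W$.

In the frame $m_\mu=\sum_{\nu\in W\mu+KQ^\vee}p^{(\nu^2-\mu^2)/2K}e^\nu$, $\mu\in P_K$, the equation $Lf=0$ is a system in the disc $|p|<1$ with a simple pole at $0$. Expanding in $e^{-\al_j}$ and $pe^\theta$, we see that $L(p^sm_\mu)$ equals $4\pi^2((\mu+\rho_k)^2-2\ka s)p^sm_\mu$ plus a combination of the other $p^{s+n}m_{\mu'}$ with $n\ge0$, $\mu'\le\mu+n\theta$. Thus \eqref{J} is found by a recursion with denominators
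\[
(\la+\rho_k)^2-(\mu+\rho_k)^2+2\ka n=(\eta,\la+\mu)+n\bigl(2K-(\theta,\la+\mu)\bigr)+2(\eta,\rho_k)+2nk_\theta,
\]
where $\mu\in P_K$, $\eta=\la+n\theta-\mu\ge0$ and $(\mu,n)\ne(\la,0)$. This is an affine function of $k$ with non-negative coefficients. Its constant term is positive. Otherwise $(\eta,\la)=(\eta,\mu)=0$ and $n(\theta,\la)=n(\theta,\mu)=nK$, which gives $\la=\mu$ and then $n=0$.

The zeros of the denominators are the excluded hyperplanes. Convergence, locally uniform in $k$, is the usual property of a regular singular point. The blocks are independent because their leading terms are.
\end{proof}

We call $J_\la$ the \emph{affine Jacobi polynomial}. Its leading term $J_\la^0=\sum a_{0,\nu}e^\nu$ is the Heckman--Opdam Jacobi polynomial.

Put $\varpi=\frac r2+\sum\bigl(k_\al+(k_\al-1)c_\al\bigr)$ and
\[
Tf(x,\tau)=f(x,\tau+1),\qquad
Sf(x,\tau)=(\tau/i)^{-\varpi}e^{-\pi iKx^2/\tau}f\Bigl(\frac x\tau,-\frac1\tau\Bigr),
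\]
with $|\arg(\tau/i)|<\pi/2$. By \eqref{modE} and the chain rule, $T$ and $S$ preserve conformal blocks, see \cite{EK}. We have $S^2f(x,\tau)=f(-x,\tau)$, so
\begin{equation}\label{TS}
TJ_\la=q^{(\la+\rho_k)^2/2}J_\la,\qquad S^2J_\la=J_{\la^*}.
\end{equation}

\begin{remark}
For $R=A_1$ and integer $k$, the products $\cE f$ are the conformal blocks of \cite{FSV} with the representation of dimension $2k-1$. For constant $k$, our $J_\la$ is the normalized affine Jack polynomial of \cite{EK,K2} times the power $k(r+|R|)$ of the Dedekind function. This factor changes $\varpi$ and multiplies the matrix of $T$ by a scalar. It does not change the matrix of $S$.
\end{remark}

\section{Elliptic Dunkl Operators and the KZB Connection}

Let $\sigma_b(a)=E(b-a)/\bigl(E(b)E(a)\bigr)$, and let $\sigma'_b(a)$ be its derivative in $a$. We use the classical identities
\begin{gather}
\sigma_b(a)=-\sigma_a(b)=-\sigma_{-b}(-a)=a^{-1}-\zeta(b)+O(a),\notag\\
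\sigma_b(a+1)=\sigma_b(a),\qquad\sigma_b(a+\tau)=e^{2\pi ib}\sigma_b(a),\notag\\
\sigma_b(a)\sigma_b(-a)=U(b)-U(a),\qquad 2\pi i\,\partial_\tau\sigma=-\partial_a\partial_b\sigma,\label{sig}\\
\sigma_{b/\tau}(a/\tau,-1/\tau)=\tau e^{-2\pi iab/\tau}\sigma_b(a,\tau).\label{modsig}
\end{gather}
For $\xi\in V$ let $\partial_\xi$ and $\partial^z_\xi$ be the derivatives in $x$ and in $z$. Define
\begin{align*}
y_\xi&=\partial_\xi-\sum k_\al(\al,\xi)\sigma_{z_\al}(x_\al)s_\al,\\
H&=\Delta-\sum\al^2k_\al\bigl(k_\al U(x_\al)+\sigma'_{z_\al}(x_\al)s_\al\bigr).
\end{align*}
In these formulas the reflections $s_\al$ act on $x$ only. The following lemma is known, see \cite{BFV,EFMV}.

\begin{lemma}\label{dunkl}
The operators $y_\xi$ commute. For an orthonormal basis $(\xi_j)$,
\[
\sum_jy_{\xi_j}^2=H+\sum\al^2k_\al^2U(z_\al).
\]
\end{lemma}
\begin{proof}
The terms of degree one in $k$, and the terms with two equal reflections, are computed directly using \eqref{sig}. It remains to show that for $w\ne1$ the sum
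\[
\sum_{\al,\beta\in R,\ s_\al s_\beta=w}k_\al k_\beta\,F(\al,\beta)\,\sigma_{z_\al}(x_\al)\,\sigma_{z_\beta}(x_{s_\al\beta})
\]
vanishes, where $F$ is the scalar product or an alternating form. In both cases $F(\beta,s_\beta\al)=-F(\al,\beta)$. So the residues of the terms $(\al,\beta)$ and $(\beta,s_\beta\al)$ on $x_\al=0$ cancel.

The sum is $P^\vee$-periodic in $x$, and the shift by $\tau\gamma$, $\gamma\in P^\vee$, multiplies it by $e^{2\pi i(\gamma,z-wz)}$. Hence it has no poles. For generic $z$ it is a holomorphic section of a nontrivial flat line bundle on a compact torus, and so it is zero.
\end{proof}

We let these operators act on functions $\Psi(x,z,\tau)$ through the product $\cE\Psi$, treating $\cE$ as $W$-invariant. That is, in $y_\xi$, $H$ and \eqref{sys} we replace $\partial_\xi$ and $\partial_\tau$ by $\partial_\xi+\partial_\xi\log\cE$ and $\partial_\tau+\partial_\tau\log\cE$. This does not affect commutation relations. Consider the system
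\begin{equation}\label{sys}
(\ka\partial^z_\xi+y_\xi)\Psi=0,\qquad(4\pi i\ka\partial_\tau-H)\Psi=0 .
\end{equation}

\begin{proposition}
The system \eqref{sys} is a flat connection on the vector bundle $\Theta$ over the complement of the divisors $z_\al\in\Z+\tau\Z$.
\end{proposition}
\begin{proof}
We have $\partial^z_\xi y_\eta=\partial^z_\eta y_\xi$, and $\partial^z_\xi H=-4\pi i\partial_\tau y_\xi$ by \eqref{sig}. Together with Lemma \ref{dunkl} this shows that the operators in \eqref{sys} commute.

Next, $B_\beta\sigma_{z_\al}(x_\al)s_\al=\sigma_{z_\al}(x_\al)s_\al B_{s_\al\beta}$, and the same holds for $\sigma'$ and for $A_\beta$. The remaining terms in \eqref{sys} commute with $A_\beta,B_\beta$. Since $\beta-s_\al\beta\in Q^\vee$, the operators \eqref{sys} commute with $A_\beta,B_\beta$, $\beta\in P^\vee$, on sections of $\Theta$.

Finally, the singular part of $y_\xi$ on $x_\al=0$ is a multiple of $x_\al^{-1}(1-s_\al)$. So $y_\xi$, and by Lemma \ref{dunkl} also $H$, creates no pole there. Translating, we see that no poles are created anywhere.
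\end{proof}

For $\mu\in P$ and $w\in W$ define
\begin{gather*}
X^\mu\Psi=\Psi(x,z-\mu,\tau),\qquad w\Psi=\Psi(w^{-1}x,w^{-1}z,\tau),\\
t_\mu\Psi=e^{\mu}\,q^{-(\mu,z)+\tau\mu^2/2}\,\Psi(x,z-\tau\mu,\tau),\\
\check S\Psi=(\tau/i)^{-\varpi-\sum c_\al}\,e^{-\pi i(Kx^2-2(x,z)+z^2/\ka)/\tau}\,\Psi\Bigl(-\frac x\tau,-\frac z\tau,-\frac1\tau\Bigr).
\end{gather*}
The operators $w$ and $t_\mu$ give an action of $\widehat W=W\ltimes P$, and
\begin{equation}\label{SX}
\check SX^{-\mu}=t_\mu\check S .
\end{equation}

\begin{lemma}
These transformations take solutions of \eqref{sys} to solutions.
\end{lemma}
\begin{proof}
This is clear for $X^\mu$, for $w$, and for the map $(x,z)\mapsto(-x,-z)$. By \eqref{SX} it remains to treat $\check S$. Up to that map and a constant, $\check S$ takes $u=\cE\Psi$ to $\tau^{-m}G\,u(x/\tau,z/\tau,-1/\tau)$, where
\[
G=e^{-\pi i(\ka x-z)^2/\ka\tau},\qquad m=\tfrac r2+\sum k_\al c_\al.
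\]
The first equation is preserved by \eqref{modsig}, since $(\ka\partial^z_\xi+\partial_\xi)G=0$ and $G(s_\al x,z)=e^{-2\pi ix_\al z_\al/\tau}G(x,z)$.

Applying $4\pi i\ka\partial_\tau-\Delta$, we get $\tau^{-m}G$ times
\[
\tau^{-2}(4\pi i\ka\partial_\tau-\Delta)u-4\pi i\ka(m-\tfrac r2)\tau^{-1}u-4\pi i\tau^{-2}(\ka\partial^z_\xi+\partial_\xi)u\big|_{\xi=z},
\]
with $u$ and its derivatives taken at the transformed point. The second term cancels the inhomogeneous term in the rule \eqref{modE} for $U$. By the first equation of \eqref{sys}, the third term cancels the extra term obtained on differentiating \eqref{modsig} in $a$.
\end{proof}

\begin{lemma}\label{dual}
If $\Psi$ is a solution, then $\psi(z,\tau)=\Psi(0,z,\tau)$ satisfies
\begin{equation}\label{dualeq}
\frac{4\pi i}{\ka}\,\partial_\tau\psi=\Delta_z\psi-\sum(\al^\vee)^2c_\al(c_\al+1)U(z_\al)\psi .
\end{equation}
\end{lemma}
\begin{proof}
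The first equation of \eqref{sys} gives
\[
\ka^2\Delta_z\Psi=\sum_jy_{\xi_j}^2\Psi+2\ka\sum k_\al(\partial_b\sigma)_{z_\al}(x_\al)s_\al\Psi .
\]
Use Lemma \ref{dunkl} and put $x=0$. There $\partial_b\sigma=U(z_\al)$, $s_\al\Psi=\Psi$ and $\partial_\tau\log\cE=0$.
\end{proof}

\section{Asymptotic Solutions and Their Monodromy}\label{asy}

In Sections \ref{asy} and \ref{ident} we assume that $k$ is small and \emph{generic}: $k=\varepsilon k^0$, where $k^0$ has positive rational values and $\varepsilon>0$ is irrational. A number in $\mathbb Q+\varepsilon\mathbb Q$ then has a well-defined $\varepsilon$-part.

Let $-\al_0$ be the highest short root, and put $a_j(v)=(\al_j^\vee,v)+\delta_{j0}$ for $0\le j\le r$. We write $k_j,\ka_j,c_j$ for $k_{\al_j},\ka_{\al_j},c_{\al_j}$. The group $\widehat W$ acts on $V$. It is generated by the reflections $s_j$ in the walls of the alcove $\cA=\{a_j>0\}$ and by the stabilizer $\Omega$ of $\cA$. Let $\cA'=\{v\mid(\al_j,v)>0\ (j\ge1),\ (\theta,v)<1\}$ be the alcove of $W\ltimes Q^\vee$. Recall that the closure of $W\cA'$ is the Voronoi cell of $Q^\vee$.

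Let $\cO=\{\nu+w\rho_k\mid\nu\in P,\ w\in W\}$. Since $\rho_k/h_k\in\cA'$, comparison of $\varepsilon$-parts shows that
\begin{equation}\label{gen}
\begin{gathered}
\text{the points $\nu+w\rho_k$ are pairwise distinct modulo $\ka Q^\vee$,}\\
a_j(v)/\ka_j\notin\Z\quad\text{for }v\in\cO .
\end{gathered}
\end{equation}
Take $b\in\cA$ and put
\[
B=\{\nu+w\rho_k\in\cO\mid\nu-b\in Kw\cA'\}.
\]
The point $\nu-b$ never lies on a wall of $W\ltimes KQ^\vee$. So $B$ does not depend on $b$, and the weights $\nu$ occurring in $B$ are a set of representatives of $P/KQ^\vee$. Since $|(\al^\vee,b)|<1$, every $v\in B$ lies in $W(\la+\rho_k)$ with $\la=w^{-1}\nu\in P_K$. Each $\la\in P_K$ occurs, namely for $\nu=\la$.

Write $z=z'+\tau z''$ with $z',z''\in V$, and put
\[
z_j=(\al_j^\vee,z)+\delta_{j0}\tau,\qquad Z_j=e^{2\pi iz_j},\qquad \be_v=q^{-(v,z)+\tau v^2/2}.
\]
Let $\cF$ be the space of solutions of \eqref{sys} on the convex domain $\cU=\{z''\in\cA\}=\{|Z_j|<1,\ 0\le j\le r\}$.

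\begin{proposition}\label{basis}
The space $\cF$ has a basis
\[
\Psi_v=\be_v\sum_{\bm\in\Z_{\ge0}^{r+1}}Z^\bm f_\bm(x),\qquad v\in B,
\]
with $f_\bm\in\C[P]$, $f_0(0)=1$, and the following properties.
\begin{enumerate}
\item[(i)] For each $j$, the function $\Psi_v/\be_v$ extends holomorphically to a neighborhood of $\{Z_l=0\ (l\ne j),\ Z_j\notin[1,\infty)\}$.
\item[(ii)] If $v\in W(\la+\rho_k)$, then $f_\bm$ involves only $e^\nu$ with $\nu\le\la+m_0\theta$.
\end{enumerate}
\end{proposition}
\begin{proof}
For the weights $\nu$ occurring in $B$, the functions
\[
\vartheta_\nu=\sum_{\beta\in Q^\vee}e^{\nu+K\beta}\exp2\pi i\bigl(-(\beta,z)+\tau(\nu,\beta)+\tau K\beta^2/2\bigr)
\]
form a frame of $\Theta$. For $\beta\ne0$ the number $(\nu-b,\beta)+K\beta^2/2$ is positive for all $b\in\cA$. So the exponential is a nonconstant monomial in $Z$, and $\vartheta_\nu=e^\nu+O(Z)$.

The entries of the connection matrix in this frame are Fourier coefficients of the operators \eqref{sys} applied to $\vartheta_\nu$. Compute them on a compact torus avoiding the poles in $x$. The product formula for $E$ shows that they are holomorphic in $Z$ near each set $\{Z_l=0\ (l\ne j),\ Z_j\ne1\}$. Thus the connection has logarithmic poles on $Z_j=0$. We have
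\begin{align*}
\sigma_b(a)&=\frac{2\pi i}{1-e^{-2\pi ia}}+\frac{2\pi i\,e^{2\pi ib}}{1-e^{2\pi ib}}+4\pi\sum_{m,n\ge1}p^{mn}\sin2\pi(ma-nb),\\
\zeta(a)&=\frac{2\pi i}{1-e^{-2\pi ia}}-\pi i+4\pi\sum_{m,n\ge1}p^{mn}\sin2\pi ma .
\end{align*}
Therefore at $Z=0$ we get $y_\xi=2\pi iD_\xi$ and $H=-4\pi^2\sum D_{\xi_j}^2$, where
\[
D_\xi=\frac{\partial_\xi}{2\pi i}+\sum k_\al(\al,\xi)\frac{1-s_\al}{1-e^{-\al}}-(\rho_k,\xi)
\]
is Cherednik's operator on $\C[P]$, here with the ordinary derivative.

The $D_\xi$ are triangular in the basis $e^\nu$. The diagonal entry at $e^\nu$ is $(\xi,\nu+w\rho_k)$, where $w^{-1}(\nu-b)$ is dominant \cite[Sect.~2]{O3}. So the exponents of the connection at $Z=0$ are those of $\be_v$, $v\in B$. By \eqref{gen} no two of them differ by an integer vector. This gives the basis, with $f_0$ an eigenfunction of the $D_\xi$. As $k\to0$ the monic eigenfunction tends to $e^\nu$, so we may normalize $f_0(0)=1$. Property (i) follows by solving the equation in the variable $Z_j$.

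For (ii), let $L_n$ be the span of the $e^\nu$ such that $w\nu\le\la+n\theta$ for all $w\in W$. It is stable under $W$ and $D_\xi$. For $\bm\neq0$ the coefficient of $Z^\bm$ in $y_\xi$ is a combination of $e^{l\al}$ and $e^{l\al}s_\al$ with $|l|\le m_0$, so it maps $L_n$ to $L_{n+m_0}$. Write $Z^\bm=p^{m_0}e^{2\pi i(\beta,z)}$ with $\beta\in Q^\vee$. By induction on $\bm$, the first equation of \eqref{sys} gives
\[
\bigl(D_\xi-(\xi,v-\ka\beta)\bigr)f_\bm\in L_{m_0}\quad\text{for all }\xi.
\]
By \eqref{gen}, $v-\ka\beta$ is not an eigenvalue on $\C[P]/L_{m_0}$. Hence $f_\bm\in L_{m_0}$.
\end{proof}

We have $X^\mu\Psi_v=q^{(\mu,v)}\Psi_v$, and these characters are distinct. The group $\Omega$ preserves $\cU$ and permutes the $Z_j$. Comparing characters and leading terms at $x=0$, we get
\begin{equation}\label{omega}
\omega\Psi_v=\Psi_{\omega v},\qquad\omega\in\Omega .
\end{equation}
On the common face of $\cU$ and $s_j\cU$ the coordinate $z_j$ is real. For $\Psi\in\cF$, continue $\Psi$ to $s_j\cU$ through the \emph{window} $0<z_j<1$, and apply $s_j$. Denote the result by $T_j\Psi\in\cF$.

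\begin{lemma}\label{hecke}
We have $T_j\Psi=e^{\pi ic_j}\Psi$ if and only if $z_j^{c_j}\Psi$ is holomorphic and $s_j$-invariant near a generic point of $z_j=0$. The operator $T_j$ maps $\Psi_v$ into the span of $\Psi_v$ and $\Psi_{s_jv}$, where $\Psi_{v'}=0$ for $v'\notin B$.
\end{lemma}
\begin{proof}
Trivialize $\Theta$ by $f(x)\mapsto f(x-z/K)$, $f\in\Theta(0,\tau)$. Near a generic point of $z_\al=0$ the system reads
\begin{equation}\label{local}
d\Psi=\bigl(-c_\al s_\al\,d\log z_\al+\text{holomorphic}\bigr)\Psi .
\end{equation}
Since $2c_\al\notin\Z$, every solution is uniquely of the form $z_\al^{-c_\al}\Phi_++z_\al^{c_\al}\Phi_-$ with $\Phi_\pm$ holomorphic. The function $\Phi_\pm$ is determined by its value at a point of the wall, which lies in the $\pm1$ eigenspace of $s_\al$. So $s_\al\Phi_\pm=\pm\Phi_\pm$ for the simultaneous action on $x$ and $z$. The wall $z_0=0$ is reduced to this case by a translation $t_\mu$. This gives the first claim and the relation
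\[
(T_j-e^{\pi ic_j})(T_j+e^{-\pi ic_j})=0 .
\]

The operator $T_j^{-1}$ is defined like $T_j$, with the window $-1<z_j<0$, and $X^\mu$ shifts windows by $(\mu,\al_j^\vee)$. Hence $T_j$ commutes with $X^\mu$ if $(\mu,\al_j^\vee)=0$, and $T_jX^\mu T_j=s_jX^\mu s_j$ if $(\mu,\al_j^\vee)=1$. In the latter case the quadratic relation shows that $T_j$ commutes with $X^\mu+s_jX^\mu s_j$. By \eqref{gen}, the eigenvalues of all these operators on $\Psi_v$ determine the pair $\{v,s_jv\}$.
\end{proof}

\begin{proposition}\label{T}
Let $v\in B$, $a=a_j(v)/\ka_j$ and $c=c_j$. Then
\[
T_j\Psi_v=\Bigl(e^{\pi ic}-\frac{\sin\pi(a+c)}{\sin\pi a}\Bigr)\Psi_v+\frac{\Gm(-a)\Gm(1-a)}{\Gm(-a-c)\Gm(1-a+c)}\,\Psi_{s_jv}.
\]
\end{proposition}
\begin{proof}
Write $\Psi_v|_{x=0}=\be_vh(Z)$. We have $\be_{s_jv}=\be_vZ_j^{a}$, so $\be=\be_vZ_j^{a/2}$ is $s_j$-invariant. Let $\varphi_a$ be the restriction of $Z_j^{-a/2}h$ to the axis $Z_l=0$, $l\ne j$. On this axis only one term of the potential in \eqref{dualeq} survives, and we obtain, with derivatives in $z_j$,
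\[
\varphi_a''+\pi^2a^2\varphi_a=\frac{\pi^2c(c+1)}{\sin^2\pi z_j}\,\varphi_a .
\]
Hence $\varphi_a(z_j)=Z_j^{-a/2}(1-Z_j)^{-c}\,{}_2F_1(-a-c,-c;1-a;Z_j)$.

The reflection $s_j$ inverts $Z_j$ and multiplies the other $Z_l$ by powers of $Z_j$. By Lemma \ref{hecke}, $T_j\Psi_v=A\Psi_v+A'\Psi_{s_jv}$ with constants $A,A'$, and we take $A'=0$ if $s_jv\notin B$. Put $x=0$, divide by $\be$, and let $Z_l\to0$ for $l\ne j$. This is allowed by Proposition \ref{basis}(i). We get
\[
\varphi_a(-z_j)=A\varphi_a(z_j)+A'\varphi_{-a}(z_j),
\]
where the left side is continued through $0<\arg Z_j<2\pi$. Gauss's connection formula between $0$ and $\infty$ gives $A=-e^{-\pi ia}\sin\pi c/\sin\pi a$ and the stated value of $A'$. This $A$ equals the stated coefficient.
\end{proof}

\section{Macdonald Polynomials and the Cherednik Operators}

We now regard an element $\phi\in\C[P]$ as a function $\phi(v)$ on $V_\C$, by $e^\nu\mapsto q^{(\nu,v)}$. The polynomial representation of the double affine Hecke algebra is given by $(\omega\phi)(v)=\phi(\omega^{-1}v)$ and
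\begin{equation}\label{DL}
(T_j\phi)(v)=e^{\pi ic_j}\phi(v)+\frac{\sin\pi(a+c_j)}{\sin\pi a}\bigl(\phi(s_jv)-\phi(v)\bigr),\qquad a=\frac{a_j(v)}{\ka_j}.
\end{equation}
For dominant $\mu$ and a reduced expression $t_\mu=s_{j_1}\cdots s_{j_l}\omega$, put
\begin{equation}\label{Y}
Y^\mu=T_{j_1}\cdots T_{j_l}\omega .
\end{equation}
This extends to a representation $\mu\mapsto Y^\mu$ of $P$. The Macdonald polynomial $P_\la\in\C[P]^W$, $\la\in P_+$, is defined by the conditions
\begin{enumerate}
\item $P_\la=e^\la+$ lower terms,
\item $\phi(Y)P_\la=\phi(-\la-\rho_k)P_\la$ for all $\phi\in\C[P]^W$.
\end{enumerate}
Its parameters are $q_\al=e^{2\pi i/\ka_\al}$ and $t_\al=e^{2\pi ic_\al}$. Let $\langle\phi\rangle$ be the coefficient of $P_0=1$ in the expansion of $\phi\in\C[P]^W$ in Macdonald polynomials.

Denote $[s]=\sin(\pi s/\ka_\al)$, the root $\al$ being clear from the context. The symbol $\prod^\la$ stands for the product over all pairs $(\al,a)$ with
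\[
\al>0,\qquad a=(\rho_k,\al^\vee)+m,\qquad m=0,1,\dots,(\la,\al^\vee)-1 .
\]

\begin{thm}[\cite{C1,C2}, {\cite[Ch.~5]{M}}]\label{mac}
The coefficients of $P_\la$ are rational functions over $\mathbb Q$ of the $q_\al,t_\al$, invariant under simultaneous inversion of these. We have $P_{\la^*}(v)=P_\la(-v)$ and
\begin{gather*}
P_\la(\rho_k)=\prodl\frac{[a+k_\al]}{[a]},\qquad
P_\la(\rho_k)P_\mu(\la+\rho_k)=P_\mu(\rho_k)P_\la(\mu+\rho_k),\\
\langle P_\la P_{\mu^*}\rangle=\delta_{\la\mu}n_\la,\qquad
n_\la=\prodl\frac{[a+k_\al][a+1-k_\al]}{[a][a+1]} .
\end{gather*}
\end{thm}

The theorem concerns independent parameters, so we must check that it specializes. The polynomial $P_\la$ has no pole when the $W$-orbits of the points $\mu+\rho_k$, with $\mu\le\la$ dominant, are distinct modulo $\ka Q^\vee$. For generic $k$ this holds for all $\la$ by \eqref{gen}. For arbitrary $k>0$ it holds for $\la\in P_K$, since then $(\mu+\rho_k)/\ka\in\cA'$. Moreover, for $k>0$ and $\la\in P_K$, \eqref{ineq} gives
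\begin{equation}\label{range}
a,\ a+1,\ a+k_\al,\ a+1-k_\al\in(0,\ka_\al)\quad\text{in }\textstyle\prod^\la .
\end{equation}
Thus $P_\la(\rho_k)$ and $n_\la$ are positive.

We also need Opdam's evaluation formula \cite{O1} for Jacobi polynomials,
\begin{equation}\label{eval}
J^0_\la(0)=\prodl\frac{a+k_\al}{a}.
\end{equation}

\section{Identification of the Monodromy with the Cherednik Operators}\label{ident}

Let $\Gm_2(s)$ be the Barnes double gamma function with periods $1,\ka_\al$. It has no zeros, its poles are the points of $-\Z_{\ge0}-\ka_\al\Z_{\ge0}$, and $\Gm_2(s)/\Gm_2(s+1)=(2\pi)^{-1/2}\ka_\al^{s/\ka_\al-1/2}\,\Gm(s/\ka_\al)$. Put
\begin{gather*}
G_\al(s)=\frac{\Gm_2(s)}{\Gm_2(s-k_\al)},\qquad
\gamma_\al(s)=\frac{G_\al(s)}{G_\al(s+1)}=\ka_\al^{c_\al}\frac{\Gm(s/\ka_\al)}{\Gm(s/\ka_\al-c_\al)},\\
\bc(v)=\prod_{\al>0}\gamma_\al\bigl((\al^\vee,v)\bigr),\qquad
\bd(v)=\prod_{\al\in R}G_\al\bigl(1+(\al^\vee,v)\bigr),\qquad\bC=\bc\,\bd .
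\end{gather*}
The function $\bd$ is $W$-invariant.

\begin{lemma}\label{C}
The functions $\bc,\bd$ are finite on $\cO$. For $v\in\cO$ we have $\bC(v)\ne0$ if and only if $v\in B$. As meromorphic functions of $v$,
\[
\bC(\omega v)=\bC(v),\qquad\bC(s_jv)=\frac{\gamma_{\al_j}(-a_j(v))}{\gamma_{\al_j}(a_j(v))}\,\bC(v).
\]
\end{lemma}
\begin{proof}
We have $\bC(v)=\prod G_\al(\ell(v))$, the product over the affine functions $\ell=(\al^\vee,\cdot)+n$, $\al\in R$, $n\in\Z$, with values in $(0,1)$ on $\cA$. The group $\Omega$ permutes these functions. The reflection $s_j$ replaces $a_j$ and $1-a_j$ by $-a_j$ and $1+a_j$, and permutes the rest. This gives the two identities.

For $v=\nu+w\rho_k$ we have $\ell(v)=m+(\al^\vee,w\rho_k)$, where $m=\lceil(\al^\vee,\nu-b)\rceil$. The $\varepsilon$-part is nonzero and less than $2h_k/\al^2$ in absolute value. So no pole of $G_\al$ or $\gamma_\al$ is met, in $\bC$, $\bc$ or $\bd$.

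A zero occurs when $\ell(v)=k_\al-n-n'\ka_\al$ with $n,n'\in\Z_{\ge0}$. Comparing $\varepsilon$-parts and using \eqref{ineq}, we find just two cases. Either $w^{-1}\al$ is simple and $m\le0$, or $w^{-1}\al=-\theta$ and $m\le-K$. Neither case occurs for any $\al$ exactly when $w^{-1}(\nu-b)\in K\cA'$.
\end{proof}

In particular $\bd(\la+\rho_k)\ne0$ for $\la\in P_K$, and $\bc$ vanishes on $W(\la+\rho_k)\setminus B$.

\begin{proposition}\label{R}
The map
\[
\cR\colon\C[P]\to\cF,\qquad\cR\phi=\sum_{v\in B}\bC(v)\phi(v)\Psi_v,
\]
intertwines the operators $T_j$, $0\le j\le r$, and $\omega\in\Omega$.
\end{proposition}
\begin{proof}
For $\omega$, use \eqref{omega} and Lemma \ref{C}. Let $v\in B$, $a=a_j(v)/\ka_j$, $c=c_j$. By Proposition \ref{T}, the coefficient of $\Psi_v$ in $T_j\cR\phi$ is
\[
\Bigl(e^{\pi ic}-\frac{\sin\pi(a+c)}{\sin\pi a}\Bigr)\bC(v)\phi(v)+\frac{\Gm(a)\Gm(1+a)}{\Gm(a-c)\Gm(1+a+c)}\,\bC(s_jv)\phi(s_jv).
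\]
This is true also when $s_jv\notin B$, because then $\bC(s_jv)=0$. By Lemma \ref{C} and the reflection formula, the coefficient of $\phi(s_jv)$ equals $\bC(v)\sin\pi(a+c)/\sin\pi a$. Compare with \eqref{DL}.
\end{proof}

By \eqref{gen} the map $\cR$ is onto. So \eqref{Y} defines a representation $Y^\mu$ of $P$ on $\cF$, and $\cR$ intertwines the two actions of $Y^\mu$.

For $\Psi\in\cF$, the solution $\check S\Psi$ is defined on $\cU'=\{z'\in\cA\}$. This domain is simply connected and meets none of the singular divisors, and $\cU\cap\cU'$ is connected. We use the intersection to identify solutions on $\cU'$ with $\cF$. Then $\check S$ becomes an invertible operator on $\cF$.

\begin{lemma}\label{fourier}
On $\cF$ we have $Y^\mu\check S=\check SX^{-\mu}$.
\end{lemma}
\begin{proof}
By \eqref{SX} it suffices to show that, for dominant $\mu$, the operator $Y^\mu$ coincides with $t_\mu$ acting on solutions on $\cU'$.

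By \eqref{Y}, $Y^\mu\Psi$ is obtained by continuing $\Psi$ along a minimal gallery from $z''\in\cA$ to $z''\in\cA-\mu$ and applying $t_\mu$. A wall is crossed through the window $0<z_\al+n\tau<1$, where $\al\in R$ and $n$ are such that $(\al^\vee,z'')+n$ vanishes on the wall and is positive on the side of departure. Since $\mu$ is dominant, $\al>0$ at every crossing. On the wall $z_\al+n\tau=(\al^\vee,z')$, and this lies in $(0,1)$ for $z'\in\cA$. So the whole continuation can be made inside $\cU'$.
\end{proof}

Let $\cF^+=\{\Psi\in\cF\mid T_j\Psi=e^{\pi ic_j}\Psi,\ 1\le j\le r\}$. For $\Psi\in\cF^+$, the section $\Phi=\cE^\vee\Psi$ is invariant under the braid group of $W$. So it is single-valued and $W$-invariant near $z=0$ away from the walls. By Lemma \ref{hecke} and Hartogs's theorem it is holomorphic near $z=0$. Conversely, this property of $\Phi$ implies $\Psi\in\cF^+$. Put $\res\Psi=\Phi|_{z=0}$.

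At $z=0$ we have $\sigma'_{z_\al}(x_\al)=-U(x_\al)$ and $\partial_\tau\log\cE^\vee=0$. Hence $\res\Psi$ is a conformal block. By \eqref{modE}, $\check S$ preserves $\cF^+$, and
\begin{equation}\label{resS}
\res\circ\,\check S=\mathrm{const}\cdot S^{-1}\circ\res .
\end{equation}
Here and below, const denotes a nonzero number independent of $\la$. For $\la\in P_K$ put
\[
\Psi^+_\la=\sum_{v\in B\cap W(\la+\rho_k)}\bc(v)\Psi_v .
\]
For $\phi\in\C[P]^W$ we have
\begin{equation}\label{Rsym}
\cR\phi=\sum_{\la\in P_K}\bd(\la+\rho_k)\,\phi(\la+\rho_k)\,\Psi_\la^+ .
\end{equation}
This vector lies in $\cF^+$ by Proposition \ref{R}. The values $\phi(\la+\rho_k)$ can be chosen freely, so $\Psi_\la^+\in\cF^+$.

\begin{proposition}\label{res}
The solutions $\Psi^+_\la$ form a basis of $\cF^+$, and
\[
\res\Psi^+_\la=\mathrm{const}\cdot J_\la/J_\la^0(0).
\]
\end{proposition}
\begin{proof}
By \eqref{local}, the lowest homogeneous term of $\Phi$ in $z$, of degree $n$, satisfies $n\Phi_n=\sum c_\al(1-s_\al)\Phi_n$. As $k$ is small, $n=0$. So $\res$ is injective, and it suffices to prove the formula.

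The function $p^{-(\la+\rho_k)^2/2\ka}\cE^\vee\Psi^+_\la$ is periodic in $\tau$ and $x$. Its coefficient at $p^ne^\nu$ is holomorphic near $z=0$. By Proposition \ref{basis}, this coefficient vanishes on an open set, hence identically, unless $n\ge0$ and $\nu\le\la+n\theta$. By the uniqueness in Proposition \ref{jacobi}, $\res\Psi^+_\la$ is a multiple of $J_\la$.

To find the multiple, put $x=0$ and take the leading term in $p$. The leading term of $\Psi_v|_{x=0}$ is a series $q^{-(v,z)}(1+O(Z_1,\dots,Z_r))$. By \eqref{dualeq} it is an eigenfunction of
\[
\Delta_z-\sum(\al^\vee)^2\,\frac{\pi^2c_\al(c_\al+1)}{\sin^2\pi z_\al}.
\]
Such a series is unique, because $v/\ka\in W\cA'$ gives $(v/\ka-\beta)^2\ne(v/\ka)^2$ for nonzero $\beta\in Q^\vee$. So the leading term of $\cE^\vee\Psi_v|_{x=0}$ is const times the Harish-Chandra series $F_{v/\ka}$ of the root system $R^\vee$ with multiplicities $-c_\al$.

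We now use Opdam's summation formula \cite[Theorem 6.1]{O2}, see also \cite{HS}. It states that
\[
\sum_{w\in W}\ \prod_{\al>0}\frac{\Gm((w\Lambda,\al))}{\Gm((w\Lambda,\al)-c_\al)}\ F_{w\Lambda}
\]
is holomorphic at $z=0$, and that its value there does not depend on $\Lambda$. For $\Lambda=(\la+\rho_k)/\ka$ the coefficients are const times $\bc(w(\la+\rho_k))$, and they vanish outside $B$. So the leading coefficient of $\res\Psi^+_\la$ at $x=0$ does not depend on $\la$. It is nonzero because $\res$ is injective.
\end{proof}

\begin{proposition}\label{key}
For $\mu\in P_K$, the solution $\check S\Psi^+_\mu$ is a nonzero multiple of $\cR P_\mu$. For $\mu\in P_+\setminus P_K$ we have $\cR P_\mu=0$.
\end{proposition}
\begin{proof}
By Lemma \ref{fourier}, $\phi(Y)\check S\Psi^+_\mu=\phi(-\mu-\rho_k)\check S\Psi^+_\mu$ for $\phi\in\C[P]^W$. So the $\check S\Psi_\mu^+$, $\mu\in P_K$, are an eigenbasis of $\cF^+$. For any $\mu\in P_+$, the vector $\cR P_\mu\in\cF^+$ satisfies the same equations. By \eqref{gen}, different $\mu\in P_+$ give different characters. Finally, $\cR P_\mu\ne0$ for $\mu\in P_K$, since $P_\mu(\rho_k)\ne0$.
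\end{proof}

Introduce the following matrices indexed by $P_K$:
\[
M_{\la\mu}=\frac{P_\mu(\la+\rho_k)}{P_\mu(\rho_k)},\qquad C_{\la\mu}=\delta_{\la\mu^*},\qquad
\Pi=\operatorname{diag}(\Pi_\la),\quad\Pi_\la=\frac{P_\la(\rho_k)^2}{n_\la}.
\]
Put $\cN=\sum_{\la\in P_K}\Pi_\la$. By Theorem \ref{mac}, $M$ is symmetric, and $M$ and $\Pi$ commute with $C$. Let $\mathbf 1$ be the column of ones and $\delta_0$ the basis column with index $0$, so that $M\delta_0=\mathbf 1$.

The next corollary is the discrete orthogonality of Macdonald polynomials, see \cite{C2,DE}. We derive it here in the form that we need.

\begin{corollary}\label{orth}
We have $(M\Pi)^2=\cN C$ and $M\Pi\mathbf 1=\cN\delta_0$.
\end{corollary}
\begin{proof}
By Proposition \ref{key} and \eqref{Rsym}, $M$ is invertible, and $P_\mu$ vanishes at all $\la+\rho_k$, $\la\in P_K$, if $\mu\notin P_K$. Hence there is a diagonal matrix $\Pi'$ such that $\langle\phi\rangle=\sum_{\la\in P_K}\Pi'_\la\phi(\la+\rho_k)$ for all $\phi\in\C[P]^W$.

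The norm formula gives $M\Pi'M\Pi=C$, and therefore $\Pi'M\Pi M=C$. Applying both identities to $\delta_0$, we get $M\Pi'\mathbf 1=\delta_0$ and $M\Pi\mathbf 1=\delta_0/\Pi'_0$. So $\Pi'=\Pi'_0\Pi$, and the coordinate with index $0$ gives $\Pi_0'=1/\cN$.
\end{proof}

\section{Action of the Modular Group}

We return to arbitrary complex multiplicities. Define the matrices $(t_{\la\mu})$ and $(s_{\la\mu})$ by
\[
TJ_\mu=\sum_{\la\in P_K}t_{\la\mu}J_\la,\qquad SJ_\mu=\sum_{\la\in P_K}s_{\la\mu}J_\la ,
\]
and put
\[
g_\la=\prodl\frac{\Gm\bigl(1-\frac{a+k_\al}{\ka_\al}\bigr)\,\Gm\bigl(1-\frac{a+1-k_\al}{\ka_\al}\bigr)}{\Gm\bigl(1-\frac{a}{\ka_\al}\bigr)\,\Gm\bigl(1-\frac{a+1}{\ka_\al}\bigr)} .
\]

\begin{thm}\label{main}
Let $R$ be a reduced irreducible root system and $K\ge1$. For $\la,\mu\in P_K$ we have
\begin{gather*}
t_{\la\mu}=q^{(\la+\rho_k)^2/2}\delta_{\la\mu},\\
s_{\la\mu}=\frac{1}{\sqrt{\cN}}\ \frac{g_\mu}{g_\la}\ \frac{P_\la(\rho_k)}{n_\la}\ P_\mu(-\la-\rho_k),\qquad
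\cN=\sum_{\nu\in P_K}\frac{P_\nu(\rho_k)^2}{n_\nu},
\end{gather*}
as meromorphic functions of $k$ in the domain $\ka\ne0$. The square root is single-valued in this domain and positive for $k>0$. For $k>0$ all the factors are finite.
\end{thm}
\begin{proof}
The first formula is \eqref{TS}. For the second, let $k$ first be small and generic. Let $d$ be the diagonal matrix with entries
\[
d_\la=\frac{\bd(\la+\rho_k)}{\bd(\rho_k)}=\prodl\frac{\gamma_\al(-a)}{\gamma_\al(a+1)}=\frac{J^0_\la(0)\,P_\la(\rho_k)}{g_\la\,n_\la}.
\]
The last equality holds factor by factor, by Theorem \ref{mac}, \eqref{eval} and the reflection formula.

By \eqref{resS}, \eqref{Rsym} and Propositions \ref{res} and \ref{key}, the matrix of $S^{-1}$ in the basis $J_\la/J^0_\la(0)$ is $dM\Xi$, with some invertible diagonal matrix $\Xi$. By \eqref{TS} its square is $C$. Applying this identity to $\delta_0$, we get $M\Xi d\,\mathbf 1=\delta_0/\Xi_0$. Corollary \ref{orth} now gives $\Xi d=\Pi/(\Xi_0\cN)$. Thus $\Xi_0^2=1/\cN$ and $\Xi=\Xi_0\Pi d^{-1}$. Since $S=S^{-1}C$, we have $\Xi_0=s_{00}$ and
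\[
s_{\la\mu}=s_{00}\,\frac{J^0_\mu(0)}{J^0_\la(0)}\,\frac{d_\la}{d_\mu}\,M_{\la\mu^*}\Pi_\mu
=s_{00}\,\frac{g_\mu}{g_\la}\,\frac{P_\la(\rho_k)}{n_\la}\,P_\mu(-\la-\rho_k).
\]

By Proposition \ref{jacobi}, the $s_{\la\mu}$ are meromorphic in $k$, and holomorphic near $k\ge0$. The small generic $k$ are dense in an open set of real parameters. So the last formula and the equation $s_{00}^2\cN=1$ hold identically.

For $k>0$ all the factors are finite and $\cN>0$, by \eqref{range}. So $s_{00}$ is real and nonzero there. At $k=0$ the $J_\la$ are orbit sums of classical theta functions, and the Poisson formula gives $s_{00}=|P/KQ^\vee|^{-1/2}$. By continuity $s_{00}>0$ for all $k>0$.
\end{proof}

For product formulas for $\cN$, see \cite{DE}. Denote $[\![s]\!]=\Gm(s/\ka_\al)/\Gm(1-s/\ka_\al)$.

\begin{corollary}\label{unitary}
Let $k>0$. The hermitian form on conformal blocks given by
\[
(J_\la,J_\mu)=\delta_{\la\mu}N_\la,\qquad
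N_\la=g_\la^2\,n_\la=\prodl\frac{[\![a]\!]\,[\![a+1]\!]}{[\![a+k_\al]\!]\,[\![a+1-k_\al]\!]},
\]
is positive definite and invariant under $S$ and $T$. Up to a factor, it is the only invariant hermitian form for which the $J_\la$ are orthogonal.
\end{corollary}
\begin{proof}
The two expressions for $N_\la$ agree by the reflection formula, and $N_\la>0$ by \eqref{range}. Clearly $T$ is unitary. In the orthonormal basis $J_\la/\sqrt{N_\la}$, the matrix of $S$ is
\[
\Sigma=\cN^{-1/2}\,\Pi^{1/2}MC\,\Pi^{1/2}.
\]
It is symmetric, and $\Sigma^2=C$. Since $|q_\al|=|t_\al|=1$, Theorem \ref{mac} shows that the coefficients of $P_\mu$ are real. So $\overline\Sigma=C\Sigma=\Sigma^{-1}$, and $\Sigma$ is unitary.

Any other such form is given in this basis by a diagonal matrix commuting with $\Sigma$. That matrix is scalar, because $\Sigma_{\la0}\neq0$ for all $\la$.
\end{proof}

\begin{example}
Let $R=A_1$ and let $k$ be a positive integer. Label $\la$ by $n=(\la+\rho_k,\al)\in\{k,\dots,\ka-k\}$. Up to factors independent of $n$, the number $g_\la$ and the leading coefficient of the $n$-th elliptic hypergeometric integral of \cite{FSV} are, respectively,
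\[
\prod_{m=1}^{k-1}\frac{\Gm(1-\frac{n+m}{\ka})}{\Gm(1-\frac{n-m}{\ka})},\qquad
\prod_{m=1}^{k-1}\frac{e^{\pi in/\ka}}{\Gm(1-\frac{n+m}{\ka})\,\Gm(\frac{n-m}{\ka})}.
\]
Their product is trigonometric. Rescaling $J_\la$ by the second number therefore removes all gamma functions from Theorem \ref{main}. The result is the $S$-matrix of \cite{FSV}, up to an overall constant.
\end{example}

\begin{remark}
For positive integer multiplicities the product for $N_\la$ telescopes:
\[
N_\la=\mathrm{const}\cdot\prod_{\al>0}\ \prod_{m=1}^{k_\al-1}\frac{[\![(\la+\rho_k,\al^\vee)-m]\!]}{[\![(\la+\rho_k,\al^\vee)+m]\!]}.
\]
For $sl_N$, the invariant form of \cite{K2} makes the $J_\la$ orthogonal. By the uniqueness in Corollary \ref{unitary}, this formula evaluates that form up to a common factor.
\end{remark}

\begin{thebibliography}{EFMV}
\bibitem[BFV]{BFV} V.~Buchstaber, G.~Felder, A.~Veselov, \emph{Elliptic Dunkl operators, root systems, and functional equations}, Duke Math. J. 76 (1994).
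\bibitem[CEE]{CEE} D.~Calaque, B.~Enriquez, P.~Etingof, \emph{Universal KZB equations I: the elliptic case}, arXiv:math/0702670.
\bibitem[C1]{C1} I.~Cherednik, \emph{Macdonald's evaluation conjectures and difference Fourier transform}, Invent. Math. 122 (1995).
\bibitem[C2]{C2} I.~Cherednik, \emph{Double affine Hecke algebras}, Cambridge Univ. Press, 2005.
\bibitem[C3]{C3} I.~Cherednik, \emph{Elliptic quantum many-body problem and double affine Knizhnik--Zamolodchikov equation}, Comm. Math. Phys. 169 (1995).
\bibitem[DE]{DE} J.~F.~van Diejen, E.~Emsiz, \emph{Orthogonality of Macdonald polynomials with unitary parameters}, arXiv:1301.1276.
\bibitem[EFMV]{EFMV} P.~Etingof, G.~Felder, X.~Ma, A.~Veselov, \emph{On elliptic Calogero--Moser systems for complex crystallographic reflection groups}, J. Algebra 329 (2011).
\bibitem[EK]{EK} P.~Etingof, A.~Kirillov, Jr., \emph{On the affine analogue of Jack's and Macdonald's polynomials}, Duke Math. J. 78 (1995); arXiv:hep-th/9403168.
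\bibitem[EM]{EM} P.~Etingof, X.~Ma, \emph{On elliptic Dunkl operators}, arXiv:0706.2152.
\bibitem[FSV]{FSV} G.~Felder, L.~Stevens, A.~Varchenko, \emph{Modular transformations of the elliptic hypergeometric functions, Macdonald polynomials, and the shift operator}, arXiv:math/0203049.
\bibitem[Ha]{Ha} Y.~Hara, \emph{Affine analogue of Jack's polynomials for $\widehat{sl}_2$}, Adv. Theor. Math. Phys. 7 (2003), 87--120.
\bibitem[HS]{HS} G.~Heckman, H.~Schlichtkrull, \emph{Harmonic analysis and special functions on symmetric spaces}, Academic Press, 1994.
\bibitem[K1]{K1} A.~Kirillov, Jr., \emph{On an inner product in modular tensor categories}, J. Amer. Math. Soc. 9 (1996), 1135--1169.
\bibitem[K2]{K2} A.~Kirillov, Jr., \emph{On inner product in modular tensor categories. II. Inner product on conformal blocks and affine inner product identities}, arXiv:q-alg/9611008.
\bibitem[M]{M} I.~G.~Macdonald, \emph{Affine Hecke algebras and orthogonal polynomials}, Cambridge Univ. Press, 2003.
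\bibitem[Mat]{Mat} A.~Matsuo, \emph{Integrable connections related to zonal spherical functions}, Invent. Math. 110 (1992).
\bibitem[O1]{O1} E.~Opdam, \emph{Some applications of hypergeometric shift operators}, Invent. Math. 98 (1989).
\bibitem[O2]{O2} E.~Opdam, \emph{An analogue of the Gauss summation formula for hypergeometric functions related to root systems}, Math. Z. 212 (1993).
\bibitem[O3]{O3} E.~Opdam, \emph{Harmonic analysis for certain representations of graded Hecke algebras}, Acta Math. 175 (1995).
\bibitem[TY]{TY} V.~Toledano Laredo, Y.~Yang, \emph{Universal KZB equations for arbitrary root systems}, arXiv:1801.10259.
\end{thebibliography}
\end{document}
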